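\documentclass{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ZZ}{\mathbf Z}

\title{Convexity of hypergraph degree sequences away from the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The degree sequences of graphs are exactly the points of a lattice that lie in a certain convex polytope, but this is known to fail for $k$-uniform hypergraphs. We show that it can fail only near the boundary of the polytope, even if one prescribes the degree of every set of $t$ vertices: each lattice point of the polytope at $\ell_\infty$-distance at least $(2k)^{32t}$ from the boundary comes from a simple $k$-uniform hypergraph, whatever the number $n$ of vertices. It follows that for all $n$, $k$, and $t$, the usual divisibility conditions suffice for the existence of a simple $t$-$(n,k,\lambda)$ design once $\lambda$ and $\binom{n-t}{k-t}-\lambda$ are at least $(2k)^{35t}$. We also prove an analogous convexity result for $k$-partite hypergraphs with parts of equal size.
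\end{abstract}

\section{Introduction}
In a $k$-uniform hypergraph, the \emph{degree} of a set of vertices is the number of hyperedges containing it. The list of degrees of all $t$-element sets is the \emph{$t$-degree sequence}, so the usual degree sequence is the case $t=1$. For graphs, the theorems of Erd\H{o}s--Gallai~\cite{ErdosGallai} and Koren~\cite{Koren} identify the degree sequences with the points of a lattice lying in a convex polytope. Klivans and Reiner~\cite{KlivansReiner} asked if this description survives for $k\geq 3$, and Liu~\cite{Liu} showed that it does not: the polytope has \emph{holes}, lattice points that are not degree sequences. Deza, Levin, Meesum, and Onn~\cite{DLMO} then proved that recognizing degree sequences is NP-complete for $k=3$. This leaves the question of where the holes are. Liu's examples are built on faces of the polytope, and Bach, Eisenbrand, and Pinchasi~\cite{BEP} showed that holes are rare in the analogous polytope for non-uniform hypergraphs.

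For $t\geq 2$ the question includes the existence problem for designs. A \emph{simple $t$-$(n,k,\lambda)$ design} is a $k$-uniform hypergraph on $n$ vertices in which every $t$-set has degree $\lambda$. Here holes occur even in the interior, since there is no projective plane of order 6 \cite{BruckRyser}. Teirlinck~\cite{Teirlinck} constructed nontrivial simple designs for every $t$, with $k=t+1$. Kuperberg, Lovett, and Peled~\cite{KLP} showed that the divisibility conditions are sufficient when the design and its complement are to have at least $(cn/t)^{ct}$ hyperedges, for an absolute constant $c$; the index $\lambda$ that this requires grows with $n$. Keevash~\cite{Keevash1, Keevash2} and Glock, K\"uhn, Lo, and Osthus~\cite{GKLO} showed that they are sufficient even for $\lambda=1$ when $n$ is large enough in terms of the other parameters. The latter theorems also cover nonconstant sequences that satisfy quasirandomness or extendability hypotheses.

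We will show in Section 2 that for all $n$ and all $k>t\geq 1$, every hole lies within $\ell_\infty$-distance $(2k)^{32t}$ of the boundary of the polytope. Thus, outside a layer whose thickness does not depend on $n$, the $t$-degree sequences are described by linear inequalities and congruences alone, however irregular or sparse they are. In Section 3 we deduce that the divisibility conditions suffice for a simple design whenever
\[(2k)^{35t}\leq\lambda\leq\binom{n-t}{k-t}-(2k)^{35t}.\]
We make no further assumption on $n$, so $k$ and $t$ may grow with it. Our results say nothing about points inside the boundary layer, and in particular they do not produce Steiner systems.

Similarly, the $t$-degree sequence of a $k$-partite hypergraph is the list of $t$-dimensional margins of a $k$-dimensional array of zeros and ones. Liu found holes here as well for $t=1$, and realizability is NP-complete for $(k,t)=(3,2)$ by a theorem of Irving and Jerrum~\cite{IrvingJerrum}. We will show in Section 4 that when the parts have equal size, the holes are again within a bounded distance of the boundary.

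Our proofs combine the rounding theorem of Beck and Fiala~\cite{BeckFiala} with the absorbing method \cite{RRS}. The absorber uses the octahedra of Graver and Jurkat~\cite{GraverJurkat} (see also \cite{GLL}). It also follows Keevash~\cite{Keevash1, Keevash2} in first correcting an error modulo a fixed integer and then finishing with ``local decoders,'' which are central in \cite{KLP} too. The main new point is that a single absorber whose $t$-degrees are bounded independently of $n$ can correct every bounded error. Such an absorber can be set aside at any point that is not close to the boundary.

\section{Hypergraph $t$-degree sequences}
Fix integers $1\leq t<k\leq n$ and put $q=(2k)^t$. We will often use that $q\geq 4$ and
\[\sum_{s=0}^t\binom ks\leq (k+1)^t\leq q.\]

All hypergraphs are simple, and we identify a hypergraph with its indicator vector. If $z$ is a vector indexed by sets of vertices of a given size, let $\partial_sz$ be the vector indexed by $s$-sets with
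\[\partial_sz(I)=\sum_{S\supset I}z_S.\]
We write $\partial=\partial_t$, so the $t$-degree sequence of a hypergraph $H$ is $\partial H$. For $z$ indexed by $k$-sets and $j\leq s\leq k$, counting in two ways gives
\begin{equation}\label{chain}
\partial_j\partial_sz=\binom{k-j}{s-j}\partial_jz.
\end{equation}

For a $k$-uniform hypergraph $K$, the $t$-degree sequences of its subhypergraphs lie in the zonotope and the lattice
\[D(K)=\{\partial c\mid c\in[0,1]^K\},\qquad L(K)=\{\partial z\mid z\in\ZZ^K\}.\]
We say that $d$ has \emph{depth at least $r$} in $D(K)$ if $d+e\in D(K)$ for every $e$ in the real span of $L(K)$ with $\|e\|_\infty\leq r$. When $K=\binom{[n]}{k}$ we write simply $D$ and $L$. If $n\geq k+t$, then by \cite{GraverJurkat, Wilson1, Wilson2} an integer vector $d$ lies in $L$ if and only if
\begin{equation}\label{div}
\binom{k-s}{t-s}\text{ divides }\partial_sd(I)\text{ for all $s\leq t$ and all $s$-sets $I$.}
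\end{equation}
In this case $D$ is full-dimensional, and depth is just $\ell_\infty$-distance to the boundary.

A \emph{signed hypergraph} is a vector indexed by $k$-sets with entries in $\{-1,0,1\}$, and its hyperedges are the sets in its support. An \emph{absorber} for $K$ is a family of signed hypergraphs, with pairwise disjoint supports contained in $K$, that has the following property: whenever $z\in\ZZ^K$ satisfies $\|\partial_sz\|_\infty\leq q$ for all $s\leq t$, the sum $y$ of some subfamily satisfies $\partial y=\partial z$. The \emph{degree} of the absorber is the largest degree of a $t$-set in the union of the supports.

\begin{lemma}\label{reduce}
If $K$ has an absorber of degree at most $\Delta$, then every $d\in L(K)$ of depth at least $\Delta$ in $D(K)$ is the $t$-degree sequence of a subhypergraph of $K$.
\end{lemma}
\begin{proof}
Let $R$ be the union of the supports of the members of the absorber, let $R^-\subset R$ consist of the hyperedges that have coefficient $-1$, and put $p=d-\partial R^-$. For $c\in[0,1]^R$ we have $\|\partial(c-R^-)\|_\infty\leq\Delta$. Hence
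\[p+D(R)\subset D(K)=D(K\setminus R)+D(R).\]
Maximizing a linear functional $w$ over both sides shows that $w(p)$ is at most the maximum of $w$ on $D(K\setminus R)$. As $w$ is arbitrary, $p=\partial c$ for some $c\in[0,1]^{K\setminus R}$.

The Beck--Fiala theorem~\cite{BeckFiala} states that if a matrix $A$ of zeros and ones has at most $q$ ones in each column, then any vector $c$ with entries in $[0,1]$ can be rounded to a vector $c'$ of zeros and ones with $\|A(c-c')\|_\infty\leq q$. Each hyperedge has at most $q$ subsets of size at most $t$, so there is a hypergraph $H\subset K\setminus R$ with $\|\partial_s(c-H)\|_\infty\leq q$ for all $s\leq t$.

Since $d\in L(K)$, there is some $z\in\ZZ^K$ with $\partial z=p-\partial H=\partial(c-H)$. By \eqref{chain}, $\partial_sz=\partial_s(c-H)$ for all $s\leq t$. Therefore the sum $y$ of some members of the absorber has $\partial y=\partial z$. Now $R^-+y$ is a subhypergraph of $R$, so $H+R^-+y$ is a subhypergraph of $K$, and its $t$-degree sequence is $d$.
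\end{proof}

It remains to build an absorber of small degree for the complete hypergraph. Let
\[M=\binom{n-t}{k-t},\qquad N=k(k-1)\cdots(k-t+1),\]
so that $2\leq N\leq k^t$. Until we reach Theorem~\ref{main}, we assume that $M\geq q^{32}$. This implies $n\geq k+t$, for otherwise $M=\binom{n-t}{n-k}\leq k^t$.

It is convenient to write vectors as polynomials, with a set $S$ corresponding to $x^S=\prod_{v\in S}x_v$. An \emph{$s$-octahedron} is a product
\[O=(x_{u_1}-x_{u_1'})\cdots(x_{u_s}-x_{u_s'})\]
involving $2s$ distinct vertices; the only $0$-octahedron is $1$. Its \emph{faces} are the $2^s$ sets in its support. An \emph{extension} of $O$ is a $(k-s)$-set $Z$ avoiding these $2s$ vertices, and then $Ox^Z$ is a signed hypergraph. A set that misses one of the pairs $\{u_i,u_i'\}$ lies in equally many positive and negative terms. Consequently
\begin{equation}\label{oct}
\partial_jO=0\text{ and }\partial_j(Ox^Z)=0\text{ for }j<s,\qquad\partial_s(Ox^Z)=O.
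\end{equation}
For $s\leq t$, the number of extensions of an $s$-octahedron is
\begin{equation}\label{ext}
\binom{n-2s}{k-s}=\binom{n-s}{k-s}\prod_{j=0}^{s-1}\frac{n-k-j}{n-s-j}\geq\frac Mq,
\end{equation}
because $\binom{n-s}{k-s}\geq M$ and each factor in the product is at least $1/k$.

Our first lemma is a form of the standard basis theorem for two-row Specht modules \cite{James}, with the basis chosen so that no face is used often.

\begin{lemma}\label{generate}
For each $s\leq t$ there is a family $\mathcal O_s$ of $s$-octahedra with the following properties.
\begin{enumerate}
\item[(a)] Each $s$-set is a face of at most $q$ members of $\mathcal O_s$.
\item[(b)] If $f$ is a vector over $\ZZ/N\ZZ$ indexed by $s$-sets and $\partial_jf=0$ for all $j<s$, then $f$ is a linear combination of members of $\mathcal O_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $s=0$ take $\mathcal O_0=\{1\}$. Otherwise call $U=\{u_1<\dots<u_s\}$ \emph{admissible} if $u_i\geq 2i$ for all $i$. Given such a set, choose $u_1',\dots,u_s'$ in turn so that $u_i'$ is one of the $2i-1$ integers immediately below $u_i$ and differs from $u_j$ and $u_j'$ for all $j<i$. Let $O_U$ be the resulting octahedron, and let $\mathcal O_s$ consist of all the $O_U$. One recovers $U$ from any face of $O_U$ by increasing each element by at most $2s-1$. Since $(2s)^s\leq q$, this proves (a).

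Order the $s$-sets by declaring that the larger of two sets is the one containing the greatest element of their symmetric difference. The largest face of $O_U$ is then $U$, and it has coefficient 1. We claim that if $f\neq 0$ is as in (b), then the largest set $U$ in its support is admissible. Subtracting $f(U)O_U$ and repeating will then prove (b), in view of \eqref{oct}.

Suppose that $u_i<2i$. Let $P=\{u_{i+1},\dots,u_s\}$ and $Y=[u_i]\setminus U$, so that $|Y|<i$. By the maximality of $U$, any set in the support of $f$ that contains $P$ has its other $i$ elements in $[u_i]$. The only such set that avoids $Y$ is $U$ itself. Inclusion-exclusion now gives
\[f(U)=\sum_{J\subset Y}(-1)^{|J|}\,\partial_{|P|+|J|}f(P\cup J)=0,\]
since $|P|+|J|<s$. This is a contradiction.
\end{proof}

Next we recall the local decoders of \cite{GraverJurkat, Wilson1}, which change the degree of a single $t$-set.

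\begin{lemma}\label{decode}
For each $t$-set $T$ there is an integer vector $z$ with $\partial z=Nx^T$ and $\|z\|_1\leq q^2$.
\end{lemma}
\begin{proof}
Choose a set $Q\supset T$ of size $k+t$. For $I\subset T$, let $K_I$ be the complete $k$-uniform hypergraph on $Q\setminus I$. In $K_I$, each $t$-subset of $Q\setminus I$ has degree $b_I=\binom{k-|I|}{t-|I|}$, which divides $N$. Put
\[z=\sum_{I\subset T}(-1)^{|I|}\frac N{b_I}K_I.\]
For a $t$-set $T'\subset Q$ we get $\partial z(T')=N\sum_{I\subset T\setminus T'}(-1)^{|I|}$, which is $N$ if $T'=T$ and 0 otherwise. Finally, $\|z\|_1\leq 2^tN\binom{k+t}{t}\leq q^2$.
\end{proof}

Since our hypergraphs must be simple, we need to remove the multiplicities from this vector.

\begin{lemma}\label{simple}
For each $t$-set $T$ there is a signed hypergraph $\Gamma$ with at most $q^4$ hyperedges such that $\partial\Gamma=Nx^T$.
\end{lemma}
\begin{proof}
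Let $Z$ and $Z'$ be extensions of an $s$-octahedron $O$, and choose a bijection $a\mapsto a'$ from $Z\setminus Z'$ to $Z'\setminus Z$. Substituting $x_a=x_{a'}+(x_a-x_{a'})$ and expanding gives
\begin{equation}\label{move}
Ox^Z=Ox^{Z'}+\sum_{\emptyset\neq I\subset Z\setminus Z'}\Big(O\prod_{a\in I}(x_a-x_{a'})\Big)x^{Z'\setminus I'},
\end{equation}
where $I'$ is the image of $I$. The term indexed by $I$ is an $(s+|I|)$-octahedron with an extension, so by \eqref{oct} it is killed by $\partial$ if $s+|I|>t$.

Write the vector $z$ of Lemma~\ref{decode} as a list of at most $q^2$ terms $\pm x^S$, each of which is a $0$-octahedron with an extension and a sign. While the list is nonempty, remove a term $\pm Ox^Z$ from it, choose an extension $Z'$ of $O$, and output $\pm Ox^{Z'}$. Then append to the list the terms of the sum in \eqref{move} with $|I|\leq t-s$, multiplied by the same sign. These steps preserve the image under $\partial$ of the sum of all terms listed or output.

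By induction on $r$, a term with $s=t-r$ leads to at most $(2k)^r$ outputs. This is clear for $r=0$, and for $r\geq 1$ we have
\[1+\sum_{i=1}^r\binom ki(2k)^{r-i}\leq 1+(\sqrt e-1)(2k)^r\leq(2k)^r.\]
Thus the process stops after at most $q^3$ outputs, which have at most $2^tq^3\leq q^4$ hyperedges in all. A given $k$-set is a hyperedge of $Ox^{Z'}$ for at most one choice of $Z'$, and by \eqref{ext} there are more than $q^4$ choices. We can therefore always choose $Z'$ so that no hyperedge is output twice. Let $\Gamma$ be the sum of the outputs.
\end{proof}

The last lemma lets us place many small hypergraphs at once without overloading any set of vertices. We say that a hypergraph \emph{covers} a set if one of its hyperedges contains that set.

\begin{lemma}\label{place}
Let $\Gamma_1,\dots,\Gamma_m$ be independent random signed hypergraphs with at most $g$ hyperedges each. Suppose that they are divided into classes, and that each class comes with integers $s\geq 0$ and $\Lambda\geq 1$ such that:
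\begin{enumerate}
\item[(a)] for each $k$-set, the expected number of $\Gamma_i$ having it as a hyperedge is at most $1/(16g)$;
\item[(b)] for each class and each $s$-set, the expected number of members of the class covering it is at most $\Lambda$.
\end{enumerate}
Then with positive probability the $\Gamma_i$ have disjoint supports and, for each class, every $s$-set has degree at most $16g^2\binom ks\Lambda$ in the union of the supports of its members.
\end{lemma}
\begin{proof}
Give each member of a class one of $16g\binom ks\Lambda$ colors, uniformly and independently. Let $B_{ij}$ be the event that $\Gamma_i$ and $\Gamma_j$ either share a hyperedge, or else have the same class and color and cover a common $s$-set. Now $\Gamma_i$ has at most $g$ hyperedges and covers at most $g\binom ks$ sets of size $s$. Conditioning on $\Gamma_i$ and using (a) and (b), we find that
\[\sum_{j\neq i}\Pr(B_{ij})\leq\frac1{16}+\frac1{16}=\frac18.\]
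The event $B_{ij}$ is mutually independent of the events that involve neither $i$ nor $j$, and the remaining events have total probability at most $\frac14$. The Lov\'asz Local Lemma \cite[Lemma 5.1.1]{AlonSpencer} therefore applies with weights $2\Pr(B_{ij})$, and with positive probability no $B_{ij}$ occurs. In that case the supports are disjoint, and each $s$-set is covered by at most one member of the class of each color.
\end{proof}

\begin{prop}\label{absorber}
If $M\geq q^{32}$, then $\binom{[n]}{k}$ has an absorber of degree at most $q^{32}$.
\end{prop}
\begin{proof}
We apply Lemma~\ref{place} with $g=q^4$ to two classes, in both of which we bound the degrees of $t$-sets.

For each $s\leq t$ and each $O\in\mathcal O_s$, the first class has $N$ members $Ox^Z$, with the extensions $Z$ chosen uniformly and independently. A $k$-set $S$ is a hyperedge of $Ox^Z$ only if it contains a face $F$ of $O$ and $Z=S\setminus F$. By Lemma~\ref{generate}(a) and \eqref{ext}, the expected number of members having $S$ as a hyperedge is at most
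\[\sum_{s=0}^tN\binom ks\cdot q\cdot\frac qM\leq\frac{q^4}M.\]

For the second class, fix a $t$-set $T_0$ and a signed hypergraph $\Gamma$ for it as in Lemma~\ref{simple}. For each $t$-set $T$ and each sign, take $q^{15}$ members $\pm\pi(\Gamma)$, where the $\pi$ are independent uniformly random permutations of $[n]$ carrying $T_0$ to $T$. These members have image $\pm Nx^T$ under $\partial$. By symmetry, the expected number of members having a given $k$-set as a hyperedge is at most
\[2q^{15}\cdot q^4\cdot\frac{\binom nt}{\binom nk}=2q^{19}\,\frac{\binom kt}{M}\leq\frac{2q^{20}}M.\]

Condition (a) holds because $16q^4(q^4+2q^{20})\leq M$. Each $t$-set lies in $M$ sets of size $k$, so condition (b) holds with $\Lambda=q^4$ for the first class and $\Lambda=2q^{20}$ for the second. We obtain a family with disjoint supports in which every $t$-set has degree at most $16q^{13}\leq q^{15}$ in the first class and at most $32q^{29}$ in the second. The sum of these bounds is at most $q^{32}$.

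To see that this family is an absorber, let $z$ be an integer vector with $\|\partial z\|_\infty\leq q$. We first select members of the first class in stages $s=0,1,\dots,t$. Suppose that the sum $y$ of the members selected before stage $s$ satisfies
\[\partial_j(z-y)\equiv 0\pmod N\qquad\text{for all }j<s.\]
By \eqref{chain} and Lemma~\ref{generate}(b), there are integers $0\leq a_O<N$ with
\[\partial_s(z-y)\equiv\sum_{O\in\mathcal O_s}a_OO\pmod N.\]
For each $O$, select $a_O$ of the $N$ members built from $O$. By \eqref{oct}, the new sum satisfies the congruence for all $j\leq s$.

After stage $t$, every entry of $\partial(z-y)$ is a multiple of $N$ and has absolute value at most $q+q^{15}\leq Nq^{15}$. Hence $\partial(z-y)$ is the image under $\partial$ of a sum of distinct members of the second class, and selecting these as well completes the proof.
\end{proof}

Our main result now follows.

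\begin{thm}\label{main}
Let $1\leq t<k\leq n$. Every $d\in L$ of depth at least $(2k)^{32t}$ in $D$ is the $t$-degree sequence of a simple $k$-uniform hypergraph on $n$ vertices.
\end{thm}
\begin{proof}
All coordinates of points of $D$ lie between 0 and $M$, so the existence of a point of depth at least $q^{32}$ forces $M\geq 2q^{32}$. Apply Lemma~\ref{reduce} and Proposition~\ref{absorber}.
\end{proof}

We have made no attempt to optimize the constant 32. For fixed $k$ and $t$, the proof also gives a randomized polynomial-time algorithm for finding the hypergraph: it uses only linear programming, linear algebra, Beck--Fiala rounding, and the Local Lemma, which is made constructive in \cite{MoserTardos}.

\section{Designs}
To apply Theorem~\ref{main} one needs a lower bound on the depth. The next proposition provides one from any fractional realization that stays slightly away from 0 and 1.

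\begin{prop}\label{deep}
Let $d=\partial c\in L$, where
\[\frac{q^{35}}M\leq c_S\leq 1-\frac{q^{35}}M\]
for every $k$-set $S$. Then $d$ is the $t$-degree sequence of a simple $k$-uniform hypergraph on $n$ vertices.
\end{prop}
\begin{proof}
The hypothesis forces $M\geq 2q^{35}$, so we may take a vector $z$ as in Lemma~\ref{decode} for some $t$-set $T_0$. For each $t$-set $T$, let $z^T$ be the average of $\pi(z)/N$ over all permutations $\pi$ carrying $T_0$ to $T$. Then $\partial z^T=x^T$ and $\|z^T\|_1\leq q^2$. By symmetry, $\sum_T|z^T_S|$ does not depend on $S$, so it is at most
\[q^2\,\frac{\binom nt}{\binom nk}\leq\frac{q^3}M.\]
If $\|e\|_\infty\leq q^{32}$, it follows that $c+\sum_Te(T)z^T$ has all of its entries in $[0,1]$, and so $d+e\in D$. Thus $d$ has depth at least $q^{32}$, and Theorem~\ref{main} applies.
\end{proof}

\begin{thm}\label{designs}
Let $1\leq t<k\leq n$, and let $\lambda$ be an integer with
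\[(2k)^{35t}\leq\lambda\leq\binom{n-t}{k-t}-(2k)^{35t}.\]
Then a simple $t$-$(n,k,\lambda)$ design exists if and only if $\binom{k-s}{t-s}$ divides $\lambda\binom{n-s}{t-s}$ for all $0\leq s\leq t$.
\end{thm}
\begin{proof}
As before, the bound on $M$ gives $n\geq k+t$. By \eqref{div}, the divisibility conditions then say exactly that the constant vector $\lambda$ lies in $L$. This is necessary for a design to exist, and it is sufficient by Proposition~\ref{deep} with $c_S=\lambda/M$.
\end{proof}

\begin{cor}\label{small}
For all $1\leq t<k\leq n$ there is a simple $t$-$(n,k,\lambda)$ design with $1\leq\lambda\leq(2k)^{36t}$.
\end{cor}
\begin{proof}
If $M\leq q^{36}$, take the complete hypergraph. Otherwise apply Theorem~\ref{designs} to a multiple $\lambda$ of $N$ between $q^{35}$ and $2q^{35}$.
\end{proof}

The exponent in Corollary~\ref{small} is best possible up to a constant factor. Indeed, for even $t$ and $n=2k$, a $t$-design has at least $\binom{n}{t/2}$ hyperedges by the inequality of Ray-Chaudhuri and Wilson~\cite{RCW}. Its index is therefore at least $\binom{2k}{t/2}\binom kt/\binom{2k}{t}$, which is of order $k^{t/2}$ for fixed $t$.

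\section{$k$-partite hypergraphs}
Now let $K$ be the complete $k$-partite hypergraph with parts $V_1,\dots,V_k$, each of size $n\geq 1$. Its subhypergraphs are the $n\times\dots\times n$ arrays of zeros and ones, and their $t$-degree sequences record the $t$-dimensional margins. These margins satisfy linear relations, so it is no longer possible to change one degree at a time as in Lemma~\ref{decode}. We will use expanders instead.

There is an absolute constant $\delta$ such that, for every $n$, some graph on $n$ vertices of maximum degree at most $\delta$ has at least $|X|$ edges leaving each set $X$ of at most $n/2$ vertices (see, for instance, \cite{Bollobas}). Place such a graph on each $V_i$ and orient its edges arbitrarily. For $J\subset[k]$, an \emph{elementary octahedron of type $J$} is a product
\[\prod_{i\in J}(x_{u_i}-x_{u_i'}),\]
where $(u_i,u_i')$ is an oriented edge in $V_i$. We regard it as an array on $V_J=\prod_{i\in J}V_i$. Each element of $V_J$ is a face of at most $\delta^{|J|}$ of these octahedra. A \emph{line sum} of an array is a sum over one coordinate with the others held fixed.

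\begin{lemma}\label{fill}
There are positive integers $A_0,A_1,A_2,\dots$, independent of $n$, with the following property. If $|J|=s$, then any integer array $f$ on $V_J$ whose line sums all vanish is an integer combination of elementary octahedra of type $J$ with coefficients of absolute value at most $A_s\|f\|_\infty$.
\end{lemma}
\begin{proof}
We may assume $f\neq 0$, so that $\|f\|_\infty\geq 1$. Take $A_0=A_1=1$. The case $s=0$ is trivial. If $s=1$, the sum of $f$ over a set $X$ has absolute value at most $\|f\|_\infty\min\{|X|,n-|X|\}$, which is at most $\|f\|_\infty$ times the number of edges leaving $X$. By the max-flow min-cut theorem, $f$ is the divergence of an integer flow of size at most $\|f\|_\infty$ on each edge, as required.

Now let $s\geq 2$ and $A=A_{s-1}$. Choose $i\in J$, label the vertices of $V_i$ by $1,\dots,n$, and let $f_1,\dots,f_n$ be the corresponding slices of $f$. Let $B$ be the linear map that sends a vector of coefficients to the corresponding combination of elementary octahedra of type $J\setminus\{i\}$. By induction there are integer vectors $a_v$ with $Ba_v=f_v$ and $\|a_v\|_\infty\leq A\|f\|_\infty$. Their sum $a$ satisfies $Ba=\sum_vf_v=0$. We will modify the $a_v$ so that their sum is zero.

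For $0\leq v\leq n$, let $b_v=\lfloor va/n\rfloor$, with the rounding done in each coordinate. Since $Ba=0$, we have $\|Bb_v\|_\infty\leq\delta^{s-1}$, and the line sums of $Bb_v$ vanish. By induction there are integer vectors $h_v$ with $Bh_v=Bb_v$ and $\|h_v\|_\infty\leq A\delta^{s-1}$, and we may take $h_0=h_n=0$. Put
\[a_v'=a_v-(b_v-h_v)+(b_{v-1}-h_{v-1}).\]
Then $Ba_v'=f_v$ and $\sum_va_v'=0$, and
\[\|a_v'\|_\infty\leq 2A\|f\|_\infty+1+2A\delta^{s-1}.\]
For each elementary octahedron $O$ of type $J\setminus\{i\}$, apply the case $s=1$ to the function $v\mapsto a_v'(O)$ on $V_i$, and multiply the result by $O$. Summing over $O$ proves the lemma with $A_s=2A+1+2A\delta^{s-1}$.
\end{proof}

\begin{prop}\label{absorber2}
There are constants $n_0$ and $\Delta$, depending only on $k$ and $t$, such that $K$ has an absorber of degree at most $\Delta$ whenever $n\geq n_0$.
\end{prop}
\begin{proof}
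Starting from $E_0=q$, define for $s=0,1,\dots,t$
\[\Lambda_s=2A_sE_s\binom ks\delta^s,\qquad\Delta_s=16\cdot 4^t\binom ks\Lambda_s,\qquad E_{s+1}=E_s+\Delta_s.\]
Let $n_0=16\cdot 2^t\sum_s\Lambda_s$ and $\Delta=\sum_s\Delta_s$.

We apply Lemma~\ref{place} with $g=2^t$ and one class for each $s\leq t$, in which we bound the degrees of $s$-sets. For each $J$ of size $s$, each elementary octahedron $O$ of type $J$, and each sign, class $s$ has $A_sE_s$ members $\pm Ox^Z$. Here the sets $Z$ are independent, and each consists of one uniformly random vertex from every part $V_i$ with $i\notin J$. A given hyperedge of $K$ belongs to at most $\Lambda_s/n^{k-s}$ members of class $s$ in expectation. This gives condition (a) for $n\geq n_0$. It also gives condition (b) with $\Lambda=\Lambda_s$, since an $s$-set lies in at most $n^{k-s}$ hyperedges of $K$. We obtain a family with disjoint supports in which every set of at least $s$ vertices has degree at most $\Delta_s$ in class $s$. In particular, its degree is at most $\Delta$.

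Let $z\in\ZZ^K$ satisfy $\|\partial_sz\|_\infty\leq q$ for all $s\leq t$. We again select members in stages $s=0,1,\dots,t$. Suppose that the sum $y$ of the members selected before stage $s$ satisfies
\[\partial_j(z-y)=0\text{ for }j<s,\qquad\|\partial_j(z-y)\|_\infty\leq E_s\text{ for }s\leq j\leq t.\]
For $|J|=s$, the line sums of the restriction of $\partial_s(z-y)$ to $V_J$ are entries of $\partial_{s-1}(z-y)$, so they vanish. (When $s=0$ there are no line sums.) By Lemma~\ref{fill} and \eqref{oct}, there are members of class $s$ whose sum $y'$ has $\partial_sy'=\partial_s(z-y)$. Moreover, $\partial_jy'=0$ for $j<s$ and $\|\partial_jy'\|_\infty\leq\Delta_s$ for $j>s$. Thus $y+y'$ satisfies the displayed conditions with $s+1$ in place of $s$. After stage $t$ we have $\partial y=\partial z$.
\end{proof}

\begin{thm}\label{partite}
For all $k>t\geq 1$ there is a constant $C$ with the following property. If $K$ is a complete $k$-partite hypergraph with parts of equal size, then every $d\in L(K)$ of depth at least $C$ in $D(K)$ is the $t$-degree sequence of a subhypergraph of $K$.
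\end{thm}
\begin{proof}
Take $C=\max\{\Delta,n_0^k\}$, with $\Delta$ and $n_0$ as in Proposition~\ref{absorber2}. If the parts have size $n<n_0$, then all coordinates of points of $D(K)$ lie between 0 and $n^{k-t}<C$, so no point has depth at least $C$. If $n\geq n_0$, apply Lemma~\ref{reduce} and Proposition~\ref{absorber2}.
\end{proof}

\end{document}
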